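\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conj*}{Conjecture}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
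\DeclareMathOperator{\re}{Re}

\title[Regulators and degree eight $L$-functions]{Regulators and non-critical values of degree eight $L$-functions of $\GSp(4)\times\GL(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Beilinson's regulator formula for degree eight $L$-functions of $\GSp(4)\times\GL(2)$ with trivial central characters, up to a non-zero element of the coefficient field and with no auxiliary period. The result holds in all cohomological weights $(k_1,k_2)$ and $\ell<k_1$, at every positive integer where Deligne cohomology has rank one, whether or not there is a pole. It also determines the period in Lemma's residue formula, which can be transcendental.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a pure motive over $\Q$, say of weight $4$, with coefficients in a number field $E$. For an integer $n\geq1$, the Deligne cohomology of $M(n+2)$ is
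\begin{equation}\label{ext}
H_\cD=\mathrm{Ext}^1_{\mathrm{MHS}^+_\R}(\R(0),M_B(n+2)_\R)=M_{dR,\R}/(F^{n+2}+M_B(n+2)^+_\R).
\end{equation}
Its determinant over $E\otimes\R$ carries the Deligne $E$-structure
$$
\cD(M)=\det\nolimits_E(M_{dR}/F^{n+2})\otimes\det\nolimits_E(M_B(n+2)^+)^{-1}.
$$

\begin{conj*}[Beilinson \cite{Be85}, see \cite{DS}]
The regulators of integral motivic cohomology classes, together with the classes of algebraic cycles if $n=1$, form an $E$-structure of $H_\cD$ with determinant $L^*(n+2,M)\cD(M)$.
\end{conj*}

This article proves the formula in this conjecture for a family of motives of rank eight. Let $\Pi$ be a globally generic cuspidal automorphic representation of $\GSp(4,\A)$. We assume that $\Pi_\infty$ lies in the discrete series packet attached to Siegel modular forms of weight $(k_1,k_2)$, where $k_1\geq k_2\geq3$. Let $\sigma$ be the cuspidal representation of $\GL(2,\A)$ generated by a newform of weight $\ell\geq2$. Throughout, $\Pi$ and $\sigma$ have trivial central characters and $E$ is the compositum of their fields of rationality. The integers
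$$
a=k_1+k_2-3,\qquad b=k_1-k_2+1,\qquad c=\ell-1
$$
are odd. The transfer of $\Pi$ to $\GL(4)$ (\cite{AS}, \cite{GT}) is either cuspidal, and then $\Pi$ is called stable, or equal to $\sigma_1\boxplus\sigma_2$ for newforms of weights $a+1$ and $b+1$, and then $\Pi$ is called endoscopic. We write $L(s,\Pi\times\sigma)$ for the degree eight $L$-function without its archimedean factor, with centre $s=1/2$.

Let $M(\Pi_f)$ and $M(\sigma_f)$ be the systems of realizations cut out in the cohomology of the Siegel threefold $S$ and of the modular curve $Y$, normalized to have weights $3$ and $1$. The first has rank four if $\Pi$ is stable, but only rank two if $\Pi$ is endoscopic. We therefore put
$$
N=\begin{cases}M(\Pi_f)&\text{if $\Pi$ is stable,}\\ M(\Pi_f)\oplus M(\sigma_{1,f})(-1)&\text{if $\Pi$ is endoscopic,}\end{cases}
$$
and $M=N\otimes M(\sigma_f)$, $M^0=M(\Pi_f)\otimes M(\sigma_f)$. Then $M$ has rank eight, and $L(s+2,M)$ and $L(s,\Pi\times\sigma)$ have the same Euler factors at almost all primes (\cite{We05}, \cite{We09}). We consider the integers $n$ such that
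\begin{equation}\label{range}
\tfrac12|b-c|<n\leq\tfrac12\min(b+c,\,a-c).
\end{equation}
For $\ell<k_1$, these are exactly the $n\geq1$ for which $H_\cD$ has rank one.

The group $H=\GL(2)\times_{\mathbb G_m}\GL(2)$ embeds in $\GSp(4)\times\GL(2)$ by the block embedding and the second projection. This gives a surface $\iota:Y_H\to S\times Y$. In section \ref{classes} we define an $E$-subspace $\cK\subset H_\cD$, spanned by regulators of Eisenstein classes pushed forward along $\iota$. For $n=1$ we also define an $E$-subspace $\cZ\subset H_\cD$, spanned by the components of the cycle class of $Y_H$.

\begin{thm}\label{main}
Let $n$ satisfy \eqref{range}.

i. If $L(s,\Pi\times\sigma)$ is holomorphic at $s=n$, then
$$\cK=L(n,\Pi\times\sigma)\,\cD(M).$$
If moreover $n=1$, then $\cZ=0$.

ii. If $L(s,\Pi\times\sigma)$ has a pole at $s=n$, then $n=1$ and
$$\cZ=\Res_{s=1}L(s,\Pi\times\sigma)\,\cD(M).$$
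\end{thm}

The classes in (i) can be taken in the motivic cohomology of $S\times Y$, except possibly when $n=1$ and $\Pi$ is the symmetric cube lift of $\sigma$. In that case we take them on a $\mathbb G_m$-torsor over $S\times Y$ which realizes the same $M$.

The starting point of this work is the theorem of Lemma \cite{Le}. For $k_1=k_2=3$ and $\ell=2$, and in the presence of a pole, it states that
\begin{equation}\label{lemma}
\cZ=p(\Pi\times\sigma)\Res_{s=1}L(s,\Pi\times\sigma)\,\cD(M^0),
\end{equation}
where $p(\Pi\times\sigma)$ is a de Rham--Whittaker period, expected there to lie in $E^\times$. Thm. \ref{main} removes the period, the hypothesis of a pole and the restriction to constant coefficients. It also shows that this expectation has to be corrected. The reason is that $M^0$ accounts for only half of the $L$-function.

\begin{cor}\label{period}
If $\Pi$ is endoscopic, then $\cD(M^0)=L(n,\sigma_1\times\sigma)\cD(M)$. Hence the factor $p(\Pi\times\sigma)$ in \eqref{lemma} lies in $L(1,\sigma_1\times\sigma)^{-1}E^\times$. If $\sigma_1$ is generated by the newform $\eta(3z)^8$, this factor lies in $\pi^7\Gamma(1/3)^{-18}\overline\Q^\times$ and is transcendental.
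\end{cor}

Sweeting \cite{Sw} extended the non-vanishing of $\cZ$ to totally real fields and to the weights with $k_2=3$. Over $\Q$, Thm. \ref{main} gives it in all weights. The models for part (i) are the theorems of Beilinson \cite{Be85} and Brunault--Chida \cite{BC} for $\GL(2)\times\GL(2)$, and of Kings \cite{Ki} for Hilbert modular surfaces. The motivic classes on $S\times Y$ are those of Hsu--Jin--Sakamoto \cite{HJS}, and their $p$-adic regulators were studied by Loeffler--Zerbes \cite{LZ}. Complex regulators of similar classes on Siegel varieties are expressed by Rankin--Selberg integrals in \cite{Le17}, \cite{CLR} and \cite{BCLR}, and we follow that method.

The method leaves a ratio of two periods: a Whittaker period of $\Pi$ and the Petersson norm of a holomorphic form. Relations between these periods were obtained by Chen (\cite{Ch2} Thm. 4.12) and, modulo $\overline\Q^\times$ for $k_2>6$, by Loeffler--Rivero \cite{LR}. We need the relation in every weight, including $k_2=3$. We derive it from the Bessel period formula of Furusawa--Morimoto \cite{FM}, from Chen's theorem on adjoint $L$-values \cite{Ch1}, and from the coherent cohomology method of Harris \cite{H04} and Loeffler--Pilloni--Skinner--Zerbes \cite{LPSZ}.

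Thm. \ref{main} is a weak form of the conjecture. We do not prove that the regulator is injective, nor that our classes are integral. The weights $\ell>k_1$ and non-trivial central characters are not treated.

Section \ref{motives} pairs $\cD(M)$, $\cK$ and $\cZ$ with a cuspidal cohomology class. Section \ref{zeta} evaluates the resulting integrals. Section \ref{relation} proves the period relation, and section \ref{proofs} concludes.

\section{Motives for $\GSp(4)\times\GL(2)$}\label{motives}

\subsection{Cohomology of Shimura varieties}\label{coh}

The $\Aut(\C)$-conjugates of $\Pi_f$ are finite parts of globally generic cuspidal representations of the same weight \cite{Ch1}. They are unitary and self-dual, as are those of $\sigma_f$, so $E$ is totally real. A number attached to $(\Pi,\sigma)$ is regarded as an element of $E\otimes\C$ by letting $(\Pi,\sigma)$ run through its conjugates.

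\begin{defn}
Let $E(i)=E\otimes\Q(i)$ and $\cG=\Aut(\C/\Q(i))$. For $x,y\in E\otimes\C$, we write $x\sim y$ if $x=uy$ with $u\in E(i)^\times$.
\end{defn}

An element of $E\otimes\C$ lies in the field $E(i)$ if and only if it is $\cG$-equivariant. We have $E(i)\cap(E\otimes\R)=E$. The representations $\Pi$ and $\sigma$ are tempered (\cite{GT}, \cite{Ca}). The values of the Euler factors of $L(s,\Pi\times\sigma)$ and $L(s,\Pi,\Ad)$ at positive integers lie in $E^\times$, by temperedness and the compatibility of the local Langlands correspondence with $\Aut(\C)$. So we pass freely to the partial $L$-functions $L^\Sigma$, where $\Sigma$ is a finite set of primes.

Let $V$ be the representation of $\mathrm{PGSp}(4)$ of highest weight $(k_1-3,k_2-3)$. For $t$ even, let $V_t$ be the representation $\Sym^t\otimes\det^{-t/2}$ of $\mathrm{PGL}(2)$. These define self-dual variations of Hodge structure of weight $0$. They come from relative Chow motives, cut out up to Tate twist in powers of the universal abelian schemes \cite{An}. Put
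\begin{align*}
M(\Pi_f)&=\Hom_{\GSp(4,\A_f)}(\Pi_f,H^3_!(S,V)\otimes E),\\
M(\sigma_f)&=\Hom_{\GL(2,\A_f)}(\sigma_f,H^1_!(Y,V_{\ell-2})\otimes E).
\end{align*}
Let $X=S\times Y$ and $\cV=V\boxtimes V_{\ell-2}$. A subscript $\fm$ denotes localization at the unramified Hecke eigenvalues of $\Pi\times\sigma$.

\begin{pro}[\cite{We05}, \cite{We09}, \cite{JS}, \cite{GeT}]\label{structure}
The spaces $H^*(X,\cV)_\fm$ and $H^*_c(X,\cV)_\fm$ are equal, cuspidal and concentrated in degree $4$. The Hodge types of $N$ are $(\frac{3\pm a}2,\frac{3\mp a}2)$ and $(\frac{3\pm b}2,\frac{3\mp b}2)$, each with multiplicity one, and the last two occur in $M(\Pi_f)$. Those of $M(\sigma_f)$ are $(\frac{1\pm c}2,\frac{1\mp c}2)$. No cuspidal representation nearly equivalent to $\Pi$, other than $\Pi$, is globally generic.
\end{pro}

On a Shimura variety of dimension $d$ we use the de Rham pairing $(2\pi i)^{-d}\int\alpha\wedge\beta$, divided by the index of the level. The volumes of $Y$, $Y_H$ and $S$ for the usual invariant measures are rational multiples of $\pi^d$. So on automorphic forms, $(2\pi i)^{-d}\int$ is integration for the Tamagawa measure, up to $\Q(i)^\times$.

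Fix $E$-rational invariant forms $(\,,\,)$ on $\Pi_f$, $\sigma_f$ and $\sigma_{1,f}$. We obtain perfect pairings $\langle\,,\,\rangle$ on $N$ and on $M(\sigma_f)$. They take values in $E$ on the de Rham realizations, and in $(2\pi i)^{-3}E$, resp. $(2\pi i)^{-1}E$, on the Betti realizations. The $\C$-linear involution $F_\infty$ induced by complex conjugation on the varieties changes their sign. Hence it preserves the product pairing on $M$.

Let $\omega_1,\omega_2\in N_\C$ and $\eta\in M(\sigma_f)_\C$ generate the Hodge components with first index $\frac{3+a}2$, $\frac{3+b}2$ and $\frac{1+c}2$. We choose them with $E$-rational images in the graded pieces $\mathrm{gr}_F$ of the de Rham realizations. Put
$$
\omega_j'=F_\infty\omega_j,\qquad\eta'=F_\infty\eta,\qquad Q_j=\langle\omega_j,\omega'_j\rangle,\qquad Q=\langle\eta,\eta'\rangle.
$$
By duality, $\omega'_j/Q_j$ and $\eta'/Q$ have $E$-rational images in $\mathrm{gr}_F$.

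We shall use the $q$-expansion principle (\cite{H86}, \cite{FC}) in the following form. Let $t_\gamma\in\widehat\Z^\times$ be the cyclotomic character of $\gamma\in\Aut(\C)$. Let $d(t)$ be $\diag(t,1)$ in $\GL(2)$, and $\diag(t,t,1,1)$ in $H\subset\GSp(4)$. Let $f$ be a holomorphic modular form on $Y$, $Y_H$ or $S$, with trivial central character, and let $\kappa$ be the sum of its weights. For a finite adelic point $g$, write
$$
f(z,g)=(2\pi i)^{\kappa/2}\sum_TA_f(T,g)e^{2\pi i\tr(Tz)}.
$$
Then the action of $\gamma$ on $f$, as a section of an algebraic vector bundle, is given by
\begin{equation}\label{qexp}
\gamma(A_f(T,g))=A_{\gamma f}(T,d(t_\gamma)g).
\end{equation}

\subsection{The Deligne rational structure and the motivic classes}

\subsubsection{The Deligne rational structure}
Let $n$ satisfy \eqref{range}, and put $\epsilon=(-1)^n$ and $m=b-c$. We omit the sign $\otimes$. Then $F^{n+2}M_\C$ is spanned by $\omega_1\eta$, $\omega_1\eta'$ and $\omega_2\eta$. The vector
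$$
\xi=\omega'_2\eta-\epsilon\,\omega_2\eta'
$$
is orthogonal to $F^{n+2}$. Since $F_\infty\xi=-\epsilon\xi$, it is also orthogonal to $M_B(n+2)^+=(2\pi i)^{n+2}M_B^\epsilon$. So $\langle\,\cdot\,,\xi\rangle$ is a linear form on $H_\cD$.

\begin{pro}\label{deligne}
The module $H_\cD$ has rank one, it is the same for $M$ and $M^0$, and
$$\langle\cD(M),\xi\rangle=(2\pi i)^{-4n}Q_1^{-1}E.$$
If $\Pi$ is endoscopic, then $\langle\cD(M^0),\xi\rangle=(2\pi i)^{-2n}E$.
\end{pro}

\begin{proof}
We compute modulo $E^\times$. Put $\omega_j^\pm=\omega_j\pm\omega'_j$ and $\eta^\pm=\eta\pm\eta'$. Let $c^\pm$ and $d^\pm$ be the coordinates of $\omega_1^\pm\wedge\omega_2^\pm$ and $\eta^\pm$ in $E$-bases of $\det N_B^\pm$ and $M(\sigma_f)_B^\pm$. The spaces $N_B^+$ and $N_B^-$ are in duality, and $\langle\omega_j^+,\omega_k^-\rangle=-2Q_j\delta_{jk}$. Therefore $c^+c^-=(2\pi i)^6Q_1Q_2$. Likewise $d^+d^-=2\pi i\,Q$.

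Let $e$ be the exterior product of the four vectors $\omega_j^+\eta^\epsilon$ and $\omega_j^-\eta^{-\epsilon}$. It is $c^+c^-(d^+d^-)^2$ times a basis of $\det M_B^\epsilon$. So
$$
\det M_B(n+2)^+=(2\pi i)^{4n}(Q_1Q_2Q^2)^{-1}\,e\,E.
$$
Let $e'$ be the exterior product of $\omega_1'\eta'$, $\omega_1'\eta$, $\omega_2'\eta'$, $\omega_2'\eta$ and $\omega_2\eta'$. Passing to $\mathrm{gr}_F$ gives
$$
\det(M_{dR}/F^{n+2})=(Q_1^2Q_2^2Q^3)^{-1}\,e'\,E.
$$
Modulo $F^{n+2}$, the four factors of $e$ have the same $\Q$-span as $\omega_1'\eta'$, $\omega_1'\eta$, $\omega_2'\eta'$ and $\omega_2'\eta+\epsilon\omega_2\eta'$. Hence $\omega_2\eta'$ is a basis of $H_\cD\otimes_\R\C$, and $e\wedge\omega_2\eta'\in\Q^\times e'$. It follows that $\cD(M)$ is generated by
$$(2\pi i)^{-4n}(Q_1Q_2Q)^{-1}\omega_2\eta'.$$
As $\langle\omega_2\eta',\xi\rangle=\pm Q_2Q$, this gives the first formula.

For $M^0$ in the endoscopic case, omit $\omega_1$. The two coefficients become $(2\pi i)^{2n}(Q_2Q)^{-1}$ and $(Q_2Q)^{-2}$. So $\cD(M^0)$ is generated by $(2\pi i)^{-2n}(Q_2Q)^{-1}\omega_2\eta'$.
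\end{proof}

\subsubsection{A branching lemma}
Let $K_\infty=\mathrm U(2)$, and let $\tau_{(x,y)}$ be its representation of highest weight $(x,y)$. Let $\fp=\fp^+\oplus\fp^-$ be the non-compact part of $\mathfrak{sp}_4(\C)$, with root vectors $X_{(x,y)}$. Let $w_\mu\in V_t$ be a vector of weight $\mu$ for $\mathrm{SO}(2)$. All these objects are taken over $\Q(i)$.

Put $\tau=\tau_{(k_2-2,-k_1)}$. It is one of the two minimal $K_\infty$-types of $\Pi_\infty$. It occurs once in $\bigwedge^3\fp\otimes V$, as the Cartan product of
$$\fp^+=\tau_{(2,0)},\qquad\textstyle\bigwedge^2\fp^-=\tau_{(-1,-3)},\qquad\tau'=\tau_{(k_2-3,3-k_1)}\subset V.$$
Let $\mathrm{pr}:\bigwedge^3\fp\otimes V\to\tau$ be the projection. For $v\in\Pi_f$, the harmonic form $\omega'_2(v)$ is the composite of $\mathrm{pr}$ with a map $\tau\to\Pi$ (\cite{BW} II.5).

\begin{lem}\label{branch}
There is an $H$-embedding $\beta:V_{2n-2}\boxtimes V_{\ell-2}\to V$ defined over $\Q$. The vector
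$$
\mathrm{pr}\big(X_{(2,0)}\wedge X_{(-2,0)}\wedge X_{(0,-2)}\otimes\beta(w_{-\mu}\otimes w_{2-\ell})\big),
$$
which has weight $(-\mu,-\ell)$, is non-zero if and only if $\mu=m$.
\end{lem}

\begin{proof}
The restriction of $V$ to $H$ is multiplicity free, so we may work over $\C$. The coordinates of any weight of $\tau$ add up to $-m-\ell$. This gives the vanishing for $\mu\neq m$.

Let $e_{\pm1},e_{\pm2}$ be a basis of the standard representation, of weights $(\pm1,0)$ and $(0,\pm1)$ for the compact torus. Let $u$ be the $H$-fixed vector in the five-dimensional constituent of its exterior square. By \eqref{range}, the integers
$$
i_1=n-1+\tfrac m2,\quad i_2=\tfrac{b+c}2-n,\quad i_3=n-1-\tfrac m2,\quad i_4=\tfrac{a-c}2-n
$$
are non-negative. As $i_1+i_2=k_1-k_2$ and $i_3+i_4=k_2-3$, we can form in $V$ the Cartan product
$$
x(z)=(e_{-1}+ze_1)^{i_1}\,e_{-2}^{i_2}\,\big((e_{-1}+ze_1)\wedge e_{-2}\big)^{i_3}\,u^{i_4}.
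$$
A Cartan product of non-zero vectors is non-zero. So $x(0)$ is a lowest weight vector for $H$, of weight $(2-2n,2-\ell)$, and this defines $\beta$. The coefficient of $z^{i_3}$ in $x(z)$ is a multiple of $\beta(w_{-m}\otimes w_{2-\ell})$.

Let $\lambda_1,\lambda_2$ be the translates by $k\in K_\infty$ of the coordinate forms of $e_{-2}$ and $e_1\wedge e_{-2}$. The linear form $\lambda_1^{k_1-k_2}\lambda_2^{k_2-3}$ on $V$ factors through $\tau'$. Since $\lambda_1(e_1)=\lambda_2(e_{-1}\wedge e_{-2})=0$, its value on $x(z)$ is
$$
z^{i_3}\lambda_1(e_{-1})^{i_1}\lambda_1(e_{-2})^{i_2}\lambda_2(e_1\wedge e_{-2})^{i_3}\lambda_2(u)^{i_4}.
$$
This is non-zero for general $k$, because $\tau_{(0,-1)}$ and $\tau_{(1,-1)}$ are irreducible. So $\beta(w_{-m}\otimes w_{2-\ell})$ has a non-zero component in $\tau'$. For $\mu=m$, the vector of the lemma is thus a Cartan product of three non-zero vectors.
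\end{proof}

\subsubsection{The cycle class and the Eisenstein classes}\label{classes}
For a Schwartz function $\phi$ on $\A^2$ and an idele class character $\chi$ with $\chi^2=1$, let $\cE(s,h,\phi)$ be the Eisenstein series on $\GL(2,\A)$ attached to the section
$$
|\det h|^s\int_{\A^\times}\phi((0,t)h)\chi(t)|t|^{2s}d^\times t.
$$
In this section $\chi=1$. At infinity we use the function of weight $\mu$
$$
\varphi_\mu(x,y)=\pi^{|\mu|/2}(x+i\,\mathrm{sgn}(\mu)y)^{|\mu|}e^{-\pi(x^2+y^2)}.
$$
Its section takes the value $\pi^{-s}\Gamma(s+|\mu|/2)$ at the identity, up to a power of $i$. Let $\varphi$ be a $\Q$-valued Schwartz function on $\A_f^2$. Let $v\in\Pi_f$ and $v'\in\sigma_f$ be $E$-rational. We work at a principal level fixing these data. By Prop. \ref{structure}, contraction with $v\otimes v'$ maps $H^4(X,\cV)_\fm$ to $M^0$.

\emph{The case $n\geq2$.} The Eisenstein symbol (\cite{Be86}, see also \cite{DS} and \cite{LSZ} \S7) gives a class $\mathrm{Eis}_\varphi\in H^1_{\mathcal M}(Y,V_{2n-2}(n))$. Its regulator is represented by a holomorphic Eisenstein $1$-form together with the function
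\begin{equation}\label{eis}
\mathbf e_\varphi=\sum_\mu c_\mu\,\cE(n,\cdot\,,\varphi_\mu\otimes\varphi)\,w_{-\mu},\qquad c_\mu\in\Q(i)^\times.
\end{equation}
No power of $2\pi i$ appears here, because at finite adelic points the sections take values in $\pi^{-n}\zeta(2n)\Q=\pi^n\Q$, as the rationality of the residues at the cusps requires. Pull back $\mathrm{Eis}_\varphi$ by the first projection $Y_H\to Y$, apply $\beta$, and push forward to $H^5_{\mathcal M}(X,\cV(n+2))$. Since $H^5(X,\cV)_\fm=0$, the localized regulator is an extension class of $\R(0)$ by $H^4(X,\cV)_\fm(n+2)$. Contracting it gives $r(\varphi,v,v')\in H_\cD$.

\emph{The case $n=1$.} Here $m=0$, and $\beta$ is an $H$-invariant vector of $\cV$. So $Y_H$ has a cycle class in $H^4(X,\cV(2))$. Contracting it gives an element $z(v,v')\in M^0_B(2)^+$ which is also de Rham rational. Let $\cZ$ be the $E$-span of the images of these elements in $H_\cD$.

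Let $\mathbf e_\varphi$ be the constant term of $\cE(s,\cdot\,,\varphi_0\otimes\varphi)$ at $s=1$. By the two Kronecker limit formulas,
$$\mathbf e_\varphi=\log\|u_\varphi\|+\text{constant}.$$
Here $\|\cdot\|$ is the Petersson metric, and $u_\varphi$ is a product of rational powers of Siegel units and of the discriminant $\Delta$. If $\int\varphi=0$, then $\Delta$ does not occur, $u_\varphi$ is a unit, and we can proceed as for $n\geq2$.

To allow any $\varphi$, consider the line bundle $\mathcal L=(\Omega^3_S)^{2}\boxtimes(\Omega^1_Y)^{-3}$ on $X$. Its restriction to $Y_H$ is the pull-back of $(\Omega^1_Y)^3$ by the first projection. Let $\widetilde X$ be the complement of the zero section in $\mathcal L^{-1}$, and let $\widetilde Y_H$ be the inverse image of $Y_H$. Then $u_\varphi\in\mathcal O(\widetilde Y_H)^\times\otimes\Q$, and it pushes forward to $H^5_{\mathcal M}(\widetilde X,\cV(3))$. The Gysin sequence and Prop. \ref{structure} give
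$$
H^4(\widetilde X,\cV)_\fm=H^4(X,\cV)_\fm,\qquad H^5(\widetilde X,\cV)_\fm=H^4(X,\cV)_\fm(-1).
$$
The second isomorphism is the residue along the zero section. It sends our class to a multiple of $[Y_H]_\fm$. We shall see in Prop. \ref{values} that $[Y_H]_\fm=0$ if $L(s,\Pi\times\sigma)$ is holomorphic at $1$. In that case the regulator again defines $r(\varphi,v,v')\in H_\cD$.

In both cases, $\cK$ is the $E$-span of the elements $r(\varphi,v,v')$.

\subsection{Computation of Poincar\'e duality pairings}
Let $\Psi\in\Pi$ be the image of a vector of weight $(-m,-\ell)$ under the map $\tau\to\Pi$ attached to $\omega_2'(v)$. Let $\Phi\in\sigma$ be the form of weight $\ell$ attached to $\eta(v')$. Give $[H]=\A^\times H(\Q)\backslash H(\A)$ its Tamagawa measure.

\begin{pro}\label{integral}
We have
\begin{align*}
\langle z(v,v'),\xi\rangle&\sim\int_{[H]}\Psi(h)\Phi(h_2)\,dh\qquad(n=1),\\
\langle r(\varphi,v,v'),\xi\rangle&\sim\int_{[H]}\Psi(h)\Phi(h_2)\,\cE(n,h_1,\varphi_m\otimes\varphi)\,dh.
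\end{align*}
In the second formula, if $n=1$, we assume that $[Y_H]_\fm=0$, and $\cE(1,\cdot)$ means the constant term of the Laurent expansion.
\end{pro}

\begin{proof}
We use the following results of \cite{BCLR}, \S2. On a smooth quasi-projective variety of dimension $d$, a class in Deligne cohomology with twist $p$ is represented by a pair of tempered currents $(\theta,T)$, where $\theta\in F^p$, $T$ has values in $\R(p-1)$, and $dT=\pi_{p-1}\theta$. Here $\pi_{p-1}$ is the projection $\C\to\R(p-1)$. This description commutes with proper push-forward, and tempered currents also compute ordinary cohomology.

Let $\alpha$ be a closed rapidly decreasing form with $\alpha,\overline\alpha\in F^{d-p+1}$. Then $(\theta,T)\mapsto T(\alpha)$ vanishes on coboundaries. To include coefficients, one applies this to the abelian scheme defining $\cV$, where $\cV$-valued forms become forms which are translation invariant on the fibres.

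Let $\alpha$ be the harmonic form $\omega_2'(v)\wedge\eta(v')$. It is cuspidal, hence rapidly decreasing. Its Hodge type is $(2-\frac m2,2+\frac m2)$, and $|m|/2\leq n-1$. So it defines a linear form on Deligne cohomology with twist $n+2$. This form factors through localization at $\fm$, as $\alpha$ is a Hecke eigenform. The class of $x\in M_{dR,\R}$ is represented by $(0,\pi_{n+1}x)$, and $\pi_{n+1}x=\frac12(x-\epsilon F_\infty x)$. Hence
$$\langle x,\xi\rangle=2\langle\pi_{n+1}x,\omega'_2\eta\rangle.$$
For $n\geq2$ our class has $T=(2\pi i)^2\iota_*\beta(\mathbf e_\varphi)$, so
\begin{equation}\label{current}
\langle r(\varphi,v,v'),\xi\rangle\sim(2\pi i)^{-2}\int_{Y_H}\beta(\mathbf e_\varphi)\wedge\iota^*\alpha.
\end{equation}
The same formula with $\mathbf e_\varphi$ replaced by $1$ computes $\langle z(v,v'),\xi\rangle$.

We now prove \eqref{current} for $n=1$. Let $y$ be the logarithm of the norm on $\widetilde X$, for the invariant metric. Let $\varrho$ be an even smooth compactly supported function on $\R$ with integral $1$. The $(1,1)$-form $\vartheta=\frac i\pi\varrho(y)\,\partial y\wedge\overline\partial y$ has integral $1$ on each fibre, and $d\vartheta$ is divisible by the curvature of $\mathcal L$. The product of this curvature with $\alpha$ is a relative Lie algebra cochain of degree $5$ for $\Pi_\infty\otimes\sigma_\infty\otimes\cV$. It is zero, since all such cochains lie in degree $4$ (\cite{BW} II.3.1 and II.5.3). So $\alpha\wedge\vartheta$ is closed, of type $(3,3)$. It is rapidly decreasing, because the metric has logarithmic growth and $y$ is bounded on its support. We may therefore use it on $\widetilde X$ in place of $\alpha$.

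On $\widetilde Y_H$, the function $\log|u_\varphi|$ is the sum of $\log\|u_\varphi\|$ and a multiple of $y$. The second term disappears on integrating along the fibres, as $\varrho$ is even. The constant in $\mathbf e_\varphi$ contributes nothing, as $[Y_H]_\fm=0$. This gives \eqref{current}.

Finally, evaluate the integrand of \eqref{current} on the four root vectors of $H$. The form $\eta(v')$ takes the value $\Phi\,w_{2-\ell}$ on $X_{(0,2)}$ and vanishes on the other three, which are then the arguments of $\omega'_2(v)$. By Lem. \ref{branch}, only the term $\mu=m$ of \eqref{eis} remains, with a coefficient in $\Q(i)^\times$.
\end{proof}

\section{Zeta integrals}\label{zeta}

\subsection{The global integral}
We need a little more generality. Let $\sigma'$ be the unitary cuspidal representation generated by a newform of weight $l$, with $1\leq l\leq k_1$, whose character $\chi$ satisfies $\chi^2=1$. Put $\mu=b+1-l$.

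Let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. Whittaker models are taken for $\psi$ on $\GL(2)$ and for $\psi^{-1}$ on the two simple root groups of $\GSp(4)$. For $\Psi\in\Pi$ and $\Phi\in\sigma'$, Novodvorsky's integral is
$$
Z(s)=\int_{[H]}\Psi(h)\Phi(h_2)\cE(s,h_1,\varphi_\mu\otimes\varphi)\,dh.
$$
It unfolds to the Whittaker functions $W$ and $W'$ of $\Psi$ and $\Phi$. In particular, the same integral vanishes for a cusp form which is not generic. For factorizable data which are unramified outside $\Sigma$, one has (\cite{Mo09} \S3)
\begin{equation}\label{euler}
Z(s)=C\,Z_\infty(s)Z_\Sigma(s)L^\Sigma(s,\Pi\times\sigma'),\qquad Z_\Sigma=\prod_{p\in\Sigma}Z_p,
\end{equation}
where
$$
Z_p(s)=\int_{N_H(\Q_p)\backslash H(\Q_p)}W_p(h)W'_p(h_2)\varphi_p((0,1)h_1)|\det h_1|^sdh,
$$
and similarly at infinity. Here $N_H$ is the upper unipotent subgroup. We give $H(\Z_p)$ volume $1$. On $H(\R)/\R^\times$ we use the measure $\pi^{-2}(y_1y_2)^{-2}dx_1dy_1dx_2dy_2\,dk$, with $dk$ of mass $1$. By the remark on volumes in section \ref{coh}, the constant $C$ then lies in $\Q^\times$.

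\subsection{Archimedean computation}
We recall Moriyama's formula (\cite{Mo04} \S3.2). There is a $\Q(i)$-basis $(x_l)_{2-k_2\leq l\leq k_1}$ of $\tau$, with $x_l$ of weight $(-\mu,-l)$, and an embedding $x_l\mapsto W_l$ of $\tau$ in the Whittaker model of $\Pi_\infty$, such that
\begin{multline}\label{moriyama}
W_l(\diag(a_1,a_2,a_1^{-1},a_2^{-1}))=\pi^{-5/2}e^{-2\pi a_2^2}\iint(4\pi^3a_1^2)^{\frac{\mu+1-s_1}2}(4\pi a_2^2)^{\frac{l-s_2}2}\\
\times\frac{\Gamma(s_1+l+k_2-2)}{\Gamma(s_1)}\,\Gamma\!\left(\tfrac{s_1+s_2+2k_2-3}2\right)\Gamma\!\left(\tfrac{s_1+s_2+1}2\right)\Gamma\!\left(\tfrac{s_1}2\right)\Gamma\!\left(-\tfrac{s_2}2\right)\frac{ds_1ds_2}{(2\pi i)^2}.
\end{multline}
The contours are vertical lines with $\re s_1>0>\re s_2$ and $\re(s_1+s_2)>-1$. The factor $\pi^{-5/2}$, which does not depend on $l$, is our normalization of the embedding. For $\sigma'_\infty$ we take the Whittaker function of weight $l$ which is supported on positive determinants and satisfies $W'_\infty(\diag(y,1))=(\pi y)^{l/2}e^{-2\pi y}$.

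The next result is a computation of \cite{Mo09} \S5. We repeat it because the dependence of the constant on $l$ matters.

\begin{pro}\label{arch}
Put $c'=l-1$. Up to a constant in $\Q(i)^\times$,
$$
Z_\infty(s)=(2\pi)^{-4s}\,\Gamma\!\left(s+\tfrac{|b-c'|}2\right)\Gamma\!\left(s+\tfrac{b+c'}2\right)\Gamma\!\left(s+\tfrac{a-c'}2\right)\Gamma\!\left(s+\tfrac{a+c'}2\right).
$$
\end{pro}

\begin{proof}
We take $\re s$ large and ignore constants in $\Q(i)^\times$. By the Iwasawa decomposition,
$$
Z_\infty(s)=\pi^{-2-s}\Gamma(s+\tfrac{|\mu|}2)\iint W_l\cdot(\pi a_2^2)^{l/2}e^{-2\pi a_2^2}a_1^{2s-2}a_2^{-2}\,d^\times a_1d^\times a_2.
$$
By Mellin inversion, the integral over $a_1$ sets $s_1=2s+\mu-1$ and contributes $(4\pi^3)^{1-s}$. The integral over $a_2$ contributes $\pi\,\Gamma(c'-s_2/2)$. Put $B=(s_1+1)/2=s+\frac{b-c'}2$ and $A=B+k_2-2=s+\frac{a-c'}2$. By Barnes' first lemma, the integral over $s_2$ is
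$$
\Gamma(A)\Gamma(B)\Gamma(A+c')\Gamma(B+c')/\Gamma(A+B+c').
$$
The denominator cancels $\Gamma(s_1+l+k_2-2)$. The duplication formula gives $\Gamma(s_1/2)\Gamma(B)/\Gamma(s_1)=2^{1-s_1}\sqrt\pi$. The total exponent of $\pi$ is
$$(-2-s)-\tfrac52+(3-3s)+1+\tfrac12=-4s,$$
and that of $2$ is $-4s$ up to an integer.
\end{proof}

\subsection{The Whittaker period and rationality of $p$-adic integrals}

\subsubsection{Definition of the period}
We realize $\Pi_f$ and $\sigma'_f$ in their Whittaker models. As in \cite{Le} \S3.3, an element $\gamma\in\Aut(\C)$ acts by
\begin{align*}
{}^\gamma W(g)&=\gamma\big(W(\diag(t_\gamma^{-3},t_\gamma^{-2},1,t_\gamma^{-1})g)\big),\\
{}^\gamma W'(g)&=|\det g|^{-l/2}\,\gamma\big(|\det g|^{l/2}W'(d(t_\gamma)^{-1}g)\big).
\end{align*}
The vectors fixed by $\Aut(\C/E)$ form our $E$-structures on $\Pi_f$ and $\sigma_f$. By \eqref{qexp}, the form $\Phi$ attached to $\eta(v')$ has Whittaker function $W'_\infty\otimes v'$, up to $E(i)^\times$.

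For $v\in\Pi_f$, map $x_l\in\tau$ to the cusp form with Whittaker function $W_l\otimes v$. Composing with $\mathrm{pr}$ gives a harmonic form $\omega^W(v)$.

\begin{defn}
The Whittaker period $P\in(E\otimes\C)^\times$ is defined by $\omega^W=P\,\omega'_2$.
\end{defn}

\begin{pro}\label{adjoint}
$P^2Q_2\sim\pi^{-6}L(1,\Pi,\Ad)$.
\end{pro}

\begin{proof}
We have $P^2Q_2=\langle F_\infty\omega^W,\omega^W\rangle$, and $F_\infty$ is right translation by $\delta=\diag(-1,-1,1,1)\in\GSp(4,\R)$. Let $v$ be the normalized paramodular newvector. Let $f$ be the cusp form with Whittaker function $W_{2-k_2}\otimes v$. By Schur orthogonality,
$$P^2Q_2\sim\int f(g)f(g\delta)\,dg$$
for the Tamagawa measure.

Comparing \eqref{moriyama} with \cite{Ch1} (1.1), we see that $f$ is $\pi^{(2a+b+3)/2}$ times Chen's normalized newform. By \cite{Ch1} Thm. 1.1, the integral for that newform equals, up to $E^\times$, the completed value of $L(s,\Pi,\Ad)$ at $1$, divided by the completed values of $\zeta$ at $2$ and $4$. This denominator lies in $\pi^3\Q^\times$. The archimedean adjoint factor is
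$$
\Gamma_\C(s+a)\Gamma_\C(s+b)\Gamma_\C(s+\tfrac{a+b}2)\Gamma_\C(s+\tfrac{a-b}2)\Gamma_\R(s+1)^2,
$$
and its value at $1$ lies in $\pi^{-2a-b-6}\Q^\times$. The exponents add up to $(2a+b+3)-3-(2a+b+6)=-6$.
\end{proof}

\subsubsection{Rationality of local integrals}

\begin{lem}\label{local}
i. The integral $Z_p(s)$ is holomorphic for $\re s>0$. There are data with $\varphi_p(0)=0$ and $Z_p(s)=1$ identically.

ii. Let $s_0>0$ lie in $\frac l2+\Z$, and let $\gamma\in\Aut(\C)$ satisfy $\chi(t_\gamma)=1$. Then
$$\gamma\big(Z_\Sigma(s_0,W,W',\varphi)\big)=Z_\Sigma(s_0,{}^\gamma W,{}^\gamma W',\gamma\circ\varphi).$$
\end{lem}

\begin{proof}
On the torus, a tempered Whittaker function is supported where the simple roots are bounded. There it is majorized by the square root of the modulus character times logarithmic factors. In the coordinates of \eqref{moriyama}, the integrand is thus bounded by $|a_1|^{2\re s}$ times such factors, on the cone $|a_1|\ll|a_2|\ll1$. This gives convergence for $\re s>0$.

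If $\varphi_p$ is the characteristic function of a small neighbourhood of $(0,1)$, then $Z_p(s)$ is a positive multiple of
$$\int W_p(\diag(\det g,1),g)W'_p(g)|\det g|^{s-1}dg,$$
taken over $\GL(2,\Q_p)$ modulo its unipotent subgroup. The first factor can be any compactly supported smooth Whittaker function of $g$ (\cite{So} \S2, \cite{RS07} \S2.5). This proves (i).

For (ii) we argue as in \cite{Le} \S3.3. The function $Z_p$ is rational in $p^{s_0-s}$ \cite{So}, and its Laurent coefficients are finite sums. Translate $h$ on the left by $(\diag(t_\gamma^{-3},1),\diag(t_\gamma^{-2},t_\gamma^{-1}))$. This shows that $\gamma$ carries these coefficients to those of the conjugate data, multiplied by $\chi_p(t_\gamma)$. The product of these signs over $\Sigma$ is $1$.
\end{proof}

By the theorems of Jacquet--Shalika and Shahidi \cite{Sha}, $L(s,\Pi\times\sigma)$ has no zero on $\re s\geq1$. Under \eqref{range} we have $c<a$. So it has a pole at $s=n$ if and only if $n=1$, $\Pi$ is endoscopic and $\sigma\simeq\sigma_2$, and the pole is then simple.

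\begin{pro}\label{values}
i. Assume that there is no pole at $s=n$. If $n=1$, then $[Y_H]_\fm=0$. For any $n$, and for factorizable rational data,
$$\langle r(\varphi,v,v'),\xi\rangle\sim P^{-1}\pi^{-4n}Z_\Sigma(n)\,L(n,\Pi\times\sigma).$$
Here $Z_\Sigma(n)$ lies in $E$, and it is non-zero for some data.

ii. Assume that there is a pole. Then the pairings $\langle z(v,v'),\xi\rangle$ span the $E(i)$-line generated by $P^{-1}\pi^{-4}\Res_{s=1}L(s,\Pi\times\sigma)$.
\end{pro}

\begin{proof}
The statement on $Z_\Sigma(n)$ follows from Lem. \ref{local}, since rational data span all data. By Prop. \ref{arch} and \eqref{range}, we have $Z_\infty(n)\sim\pi^{-4n}$. The form $\Psi$ of Prop. \ref{integral} has Whittaker function $P^{-1}W_\ell\otimes v$.

For $n=1$, the Eisenstein series has the constant residue $\frac12\int\varphi$, so
$$
\Res_{s=1}Z(s)=\tfrac12\Big(\int\varphi\Big)\int_{[H]}\Psi(h)\Phi(h_2)\,dh.
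$$
With \eqref{euler} and the first formula of Prop. \ref{integral}, this gives (ii). If there is no pole, it shows that the period over $[H]$ vanishes on $\Pi\times\sigma$. The period also vanishes for the other representations nearly equivalent to $\Pi$, as they are not generic. Hence $[Y_H]_\fm$ is orthogonal to the classes of the form $\omega'_2\eta$. Being $F_\infty$-invariant, it is orthogonal to all classes of type $(2,2)$, so it is zero. The formula in (i) now follows from Prop. \ref{integral} and \eqref{euler}.
\end{proof}

\section{A period relation}\label{relation}

By Prop. \ref{deligne} and Prop. \ref{values}, the main theorem reduces to the following statement.

\begin{pro}\label{PQ}
$P\sim Q_1$.
\end{pro}

\subsection{The endoscopic case}\label{endo}
Let $f$ be the normalized newform of $\sigma$. By \eqref{qexp}, we have $Q\sim\pi^{\ell-1}\int|f|^2y^{\ell-2}dx\,dy$, and likewise for $Q_1$ and $\sigma_1$. So Rankin's residue formula and Shimura's theorem (\cite{Shi} Thm. 3) read
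\begin{equation}\label{shimura}
\Res_{s=1}L(s,\sigma\times\sigma)\sim\pi^2Q,\qquad L(n,\sigma_1\times\sigma)\sim\pi^{2n}Q_1\quad(1\leq n\leq\tfrac{a-c}2).
\end{equation}
Prop. \ref{PQ} concerns $\Pi$ alone. We may therefore take $\sigma=\sigma_2$ and $n=1$, which satisfy \eqref{range}. The classes $z(v,v')$ and $\omega_2\eta'/Q$ have rational images in $\mathrm{gr}_F^2$. Hence
$$\langle z(v,v'),\xi\rangle=2\langle z(v,v'),\omega_2\eta'\rangle\in QE.$$
By Prop. \ref{values} (ii) and \eqref{shimura}, we get $Q\sim P^{-1}Q_1Q$. This proves Prop. \ref{PQ} for endoscopic $\Pi$.

\subsection{An auxiliary central value}
From now on $\Pi$ is stable. Put $j=k_1-k_2$. Let $K$ be an imaginary quadratic field with character $\chi_K$, and let $\cG_K=\Aut(\C/K(i))$. We call a character $\Lambda$ of $\A_K^\times/K^\times\A^\times$ admissible if $\Lambda^2\neq1$ and $\Lambda_\infty(z)=(z/|z|)^{\pm j}$. Its automorphic induction $\sigma_\Lambda$ is then cuspidal, of weight $j+1$ and character $\chi_K$. For $\gamma\in\cG_K$, the character ${}^\gamma\Lambda$ with finite part $\gamma\circ\Lambda_f$ is admissible with the same infinite part. A quantity $x(\Pi,\Lambda)$ is called $\cG_K$-equivariant if $\gamma x(\Pi,\Lambda)=x({}^\gamma\Pi,{}^\gamma\Lambda)$ for all $\gamma\in\cG_K$.

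\begin{pro}\label{central}
For admissible $\Lambda$, the quantity
$$\pi^{-2}L^\Sigma(\tfrac12,\Pi\times\sigma_\Lambda)/(PQ_2)$$
is $\cG_K$-equivariant.
\end{pro}

\begin{proof}
We follow \cite{H04} and \cite{LPSZ}. In section \ref{zeta}, take $\sigma'=\sigma_\Lambda$, so that $l=j+1$ and $\mu=1$. The series $\cE(\frac12,\cdot\,,\varphi_1\otimes\varphi)$ is holomorphic of weight one. Up to sign, its Whittaker function is the product of $2(\pi y)^{1/2}e^{-2\pi y}$ and of
$$
g\mapsto|\det g|^{1/2}\int_{\A_f^\times}\int_{\A_f}\varphi((t,x)g)\,\psi(-x/t)\chi_K(t)\,dx\,d^\times t.
$$
An element $\gamma\in\cG_K$ carries the last function to the one attached to $\gamma\circ\varphi$, because $\chi_K(t_\gamma)=1$. Now regard $\cE(\frac12,h_1)\Phi(h_2)$ as a holomorphic form of weight $(1,l)$ on $Y_H$. Its Fourier expansion carries the factor $\pi^{(1+l)/2}$. So by \eqref{qexp}, it depends $\cG_K$-equivariantly on $\varphi$ and on the finite Whittaker function of $\Phi$.

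By the BGG decomposition (\cite{FC} VI.5), the image of $\omega'_2(v)/Q_2=\omega^W(v)/(PQ_2)$ in $\mathrm{gr}_F$ is a class in coherent $H^2$ of a toroidal compactification of $S$. Its coefficients are the subcanonical bundle of weight $(k_2-1,3-k_1)$. This class depends equivariantly on $v$.

On $Y_H$ this bundle splits into line bundles, one of which has weight $(1,2-l)$. That line bundle is Serre dual to the one of weight $(1,l)$. Restrict the class to $Y_H$, project it, and pair it with $\cE\Phi$. These operations are defined over $\Q$, so the result is $\cG_K$-equivariant.

By \cite{H90} \S3, the pairing is $(2\pi i)^{-2}$ times the integral over $Y_H$ of the Dolbeault representatives. The vector of $\tau$ which occurs is the Cartan product of $X_{(-2,0)}\wedge X_{(0,-2)}$ with the vector of weight $(1,2-l)$ in $\tau_{(k_2-1,3-k_1)}$. It is a non-zero multiple of $x_l$. So the pairing is $Z(\frac12)/(PQ_2)$, up to a constant in $\Q(i)^\times$. By Prop. \ref{arch}, $Z_\infty(\frac12)\in\pi^{-2}\Q(i)^\times$. We conclude by \eqref{euler} and Lem. \ref{local}.
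\end{proof}

\subsection{Bessel periods}
Let $\Pi^H_\infty$ be the holomorphic discrete series with minimal $K_\infty$-type $\rho=\tau_{(k_1,k_2)}$. Since $\Pi$ is stable, $\Pi^H=\Pi_\infty^H\otimes\Pi_f$ is cuspidal automorphic. The class $\omega_1(v)$ is a holomorphic Siegel modular form of weight $\rho$ belonging to $\Pi^H$. We denote its coefficients in \eqref{qexp} by $A_v(T,g)$.

Let $U=\{u(x)\}$ be the unipotent radical of the Siegel parabolic. For a non-degenerate symmetric matrix $T$, put $\psi_T(u(x))=\psi(\tr Tx)$. Let $R_T=\{g:{}^tgTg=\det(g)T\}$, embedded in $\GSp(4)$ by $g\mapsto\diag(g,\det(g)\,{}^tg^{-1})$. If $T$ is rational and positive definite, then $R_T(\Q)=K^\times$ with $K=\Q(\sqrt{-\det T})$. The Bessel period of $f\in\Pi^H$ is
$$
B(f)=\int_{\A^\times R_T(\Q)\backslash R_T(\A)}\int_{U(\Q)\backslash U(\A)}f(ur)\,\psi_T(u)^{-1}\Lambda(r)^{-1}du\,dr.
$$
For $T=\diag(1,D)$, put $g_D=\diag(1,D^{-1/2},1,D^{1/2})\in\mathrm{Sp}(4,\R)$. Let $w\in\rho$ be a $\Q(i)$-rational vector of weight $\pm j$ for $\mathrm{SO}(2)\subset K_\infty$. Let $f_v\in\Pi^H$ be the right translate by $g_D$ of the $w$-component of $\omega_1(v)$.

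\begin{lem}\label{exist}
Let $q$ be any prime. There are a positive definite $T=\diag(1,D)$ with $q$ split in $K$, an admissible $\Lambda$, a choice of $w$ and an $E$-rational pure tensor $v$ such that $B(f_v)\neq0$.
\end{lem}

\begin{proof}
We first choose the vector at $q$. Fix a split $T_0$ over $\Q_q$, and a character $\lambda$ of $R_{T_0}(\Q_q)/\Q_q^\times\simeq\Q_q^\times$ with $\lambda^2$ ramified. As $\Pi_q$ is generic, it has a non-zero $(T_0,\lambda)$-Bessel functional (\cite{RS16} Prop. 3.4.2). Choose $v_0$ outside its kernel which transforms by $\lambda$ under $\Z_q^\times$.

Let $\mathcal O$ be the orbit of $T_0$ under a compact open subgroup of the Siegel Levi fixing $v_0$. It is compact and open. Integrate the $U(\Q_q)$-translates of $v_0$ against the Fourier transform of $1_{\mathcal O}$. We obtain a vector $v_q$ with $\Theta(v_q)=1_{\mathcal O}(T)\Theta(v_0)$ for every $\psi_T$-equivariant functional $\Theta$. In particular $v_q\neq0$. If a $(T,\Lambda_q)$-Bessel functional is non-zero on $v_q$, then $T\in\mathcal O$, so $T$ is split. Conjugating $T$ back to $T_0$ shows moreover that $\Lambda_q^2$ is ramified.

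Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $T>0$, the Lie algebra of $R_T(\R)/\R^\times$ acts on the $T$-th Fourier coefficient through $d\rho(TJ)$. Its eigenvalues are $i\nu\sqrt{\det T}$, with $\nu$ even and $|\nu|\leq j$. We claim that some $A_{v_q\otimes v^q}(T,1)$ has a non-zero component with $\nu=\pm j$.

Suppose not. The polynomial matrix
$$
\mathsf D(T)=\prod_{0\leq\nu<j,\ \nu\text{ even}}\big(d\rho(TJ)^2+\nu^2\det T\big)
$$
is non-zero and kills all the other components. So it defines a non-zero constant coefficient holomorphic differential operator $\mathsf D$ which kills every $F=\omega_1(v_q\otimes v^q)(\cdot\,,1)$. By weak approximation, one such $F$ is non-zero.

The elements $g\in\mathrm{Sp}(4,\Q)$ which fix $v_q$ are dense in $\mathrm{Sp}(4,\R)$, and for these $F|g$ is of the same form. Hence $\mathsf D(F|g)=0$ for all $g\in\mathrm{Sp}(4,\R)$. Now the linear forms on holomorphic jets at the point $iI_2$ constitute the generalized Verma module of $\rho$, which is irreducible since $k_2\geq3$. Evaluation on the functions $F|g$ is a non-zero homomorphism from this module to $C^\infty(\mathrm{Sp}(4,\R))$, so it is injective. But the rows of $\mathsf D$ lie in its kernel. This contradiction proves the claim.

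Expand this component of the $T$-th Fourier coefficient on the compact group $\A^\times R_T(\Q)\backslash R_T(\A)$. We find a character $\Lambda$ of infinite type $\pm j$ whose Bessel period is non-zero. By the choice of $v_q$, the prime $q$ splits in $K$ and $\Lambda^2\neq1$. A rational element of the Levi with positive similitude brings $T$ to the form $\diag(1,D)$. Finally, $B(f_v)$ is linear in $v$, so $v$ can be replaced by an $E$-rational pure tensor.
\end{proof}

Fix such data. Since $\Pi^H$ is tempered with trivial central character, \cite{FM} Thm. 1.2 gives, for $\Sigma$ large,
\begin{equation}\label{FM}
\frac{|B(f_v)|^2}{\|f_v\|^2}=C'\,\frac{\zeta^\Sigma(2)\zeta^\Sigma(4)\,L^\Sigma(\frac12,\Pi\times\sigma_\Lambda)}{L^\Sigma(1,\Pi,\Ad)\,L^\Sigma(1,\chi_K)}\,I_\infty\prod_{p\in\Sigma}I_p.
\end{equation}
The norm is taken for the Tamagawa measure, and
$$
I_p=I_p(v,\Lambda)=\int_{R_T(\Q_p)/\Q_p^\times}\int^{\mathrm{st}}_{U(\Q_p)}\frac{(urv_p,v_p)}{(v_p,v_p)}\,\psi_T(u)^{-1}\Lambda(r)^{-1}du\,dr.
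$$
The inner integral is the stable value of the integrals over large compact open subgroups. The factor $I_\infty$ is defined similarly. We take Lebesgue measure on $U(\R)$, mass $1$ on $R_T(\R)/\R^\times$, and measures with rational volumes at the finite places. Then $C'$ lies in $\Q^\times$, and it is the same for all conjugates of $(\Pi,\Lambda)$.

In scalar weight, the next integral is computed exactly in \cite{DPSS}.

\begin{lem}\label{Iinf}
$I_\infty\in\pi^{\kappa-1}e^{-8\pi}K(i)$, where $\kappa=k_1+k_2$.
\end{lem}

\begin{proof}
The vector $g_Dw$ transforms by $\Lambda_\infty$ under $R_T(\R)$, so only the integral over $U(\R)$ remains. Conjugation by $g_D$ reduces us to $T=I_2$, at the cost of a factor $D^{-3/2}\in K(i)$.

Put $z=I_2-ix/2$. The matrix coefficients of $u(x)$ on the minimal $K_\infty$-type are those of $\rho(z^{-1})$. Hence
$$(u(x)w,w)/(w,w)=\mathsf p(z^{-1})\det(z)^{-3},$$
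where $\mathsf p$ is a homogeneous polynomial of degree $\kappa-6$ over $\Q(i)$. This function of $x$ is integrable.

We have $\int_{y>0}\det(y)^{3/2}e^{-\tr zy}dy=\frac{3\pi}2\det(z)^{-3}$. Differentiating in $z$ gives, for each homogeneous polynomial $\mathsf q$, a polynomial $\tilde{\mathsf q}$ of the same degree with
$$
\int_{y>0}\mathsf q(y)\det(y)^{3/2}e^{-\tr zy}dy=\pi\,\tilde{\mathsf q}(z^{-1})\det(z)^{-3}.
$$
The linear map $\mathsf q\mapsto\tilde{\mathsf q}$ is defined over $\Q$. It is injective, hence bijective. Write $\mathsf p=\tilde{\mathsf q}$. By Fourier inversion at $y=4\pi I_2$, the integral against $e^{-2\pi i\tr x}$ is a rational multiple of
$$\pi^{-1}\cdot\pi^3\cdot\mathsf q(4\pi I_2)(4\pi)^3e^{-8\pi}.\qedhere$$
\end{proof}

\begin{lem}\label{Ip}
For $\gamma\in\cG_K$, we have $\gamma\,I_p(v,\Lambda)=I_p(d(t_\gamma)\,{}^\gamma v,{}^\gamma\Lambda)$.
\end{lem}

\begin{proof}
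For fixed $r$, the inner integral is a finite sum. Applying $\gamma$ replaces $(v,\Lambda,\psi_T)$ by $({}^\gamma v,{}^\gamma\Lambda,\psi_{t_\gamma T})$. Conjugation by $d(t_\gamma)$, which commutes with $R_T$, restores $\psi_T$. This proves the lemma if $p$ is not split in $K$, since the outer integral is then a finite sum as well.

If $p$ is split, we may assume that $T=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The outer integral is then over $r(y)=\diag(y,1,1,y)$, for $y\in\Q_p^\times$. Let $J_0$ be a compact open subgroup of the Levi fixing $v_p$. The function $u\mapsto(ur(y)v_p,v_p)$ is invariant under conjugation by $J_y=J_0\cap r(y)J_0r(y)^{-1}$. So its Fourier transform is constant on the $J_y$-orbit of $T$.

Using diagonal and unipotent elements of $J_y$, one sees that this orbit contains $T+T'$ whenever
$$
|T'_{11}|\leq\varepsilon\min(1,|y|^{-1}),\qquad|T'_{12}|\leq\varepsilon,\qquad|T'_{22}|\leq\varepsilon\min(1,|y|),
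$$
with $\varepsilon>0$ independent of $y$. Hence there is a compact open subgroup $U_0\subset U(\Q_p)$, independent of $y$, such that the stable integral is the integral over $U_0\cdot r(y)U_0r(y)^{-1}$. It therefore equals
$$
\mathrm{vol}(U_0)\max(|y|,|y|^{-1})\,(r(y)v_1,v_1)/(v_p,v_p),
$$
where $v_1$ is the $(U_0,\psi_T)$-projection of $v_p$ and the pairing is the hermitian one.

Group the outer integral according to the valuation of $y$. We get two series, and they converge absolutely because $\Pi_p$ is tempered. By Casselman's description of the asymptotics of matrix coefficients (\cite{Cas} \S4), their terms eventually satisfy linear recurrences. So each sum is the value at $1$ of a rational generating function. The same holds for the conjugate data. As $\gamma$ matches the series term by term, it matches their sums.
\end{proof}

\begin{pro}\label{bessel}
For the data of Lem. \ref{exist}, the quantity
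$$\pi^4Q_1L^\Sigma(\tfrac12,\Pi\times\sigma_\Lambda)/L^\Sigma(1,\Pi,\Ad)$$
is non-zero and $\cG_K$-equivariant.
\end{pro}

\begin{proof}
We have $B(f_v)=\pi^{\kappa/2}e^{-4\pi}\mathcal B(v,\Lambda)$. Here $\mathcal B(v,\Lambda)$ is a finite sum, over representatives $r\in R_T(\A_f)$, of $\Lambda(r)^{-1}$ times a fixed $K(i)$-linear form in $A_v(T,r)$. By \eqref{qexp},
$$\gamma\mathcal B(v,\Lambda)=\mathcal B(d(t_\gamma){}^\gamma v,{}^\gamma\Lambda)\qquad(\gamma\in\cG_K).$$
Also by \eqref{qexp}, the $A_v(T,r)$ have coordinates in $E\Q^{ab}$. The values of $\Lambda_f$ lie in a CM field. So $\mathcal B$ lies in a CM field, and $\gamma(|\mathcal B|^2)=|\gamma\mathcal B|^2$.

The class $\omega_1(v)$ lies in the last step of the Hodge filtration, so it is itself de Rham rational over the totally real field $E$. Its complex conjugate is thus $\omega_1'(v)$, and $\|f_v\|^2\sim Q_1$.

We have $\zeta^\Sigma(2)\zeta^\Sigma(4)\in\pi^6\Q^\times$ and $L^\Sigma(1,\chi_K)\in\pi K(i)^\times$. All factors in \eqref{FM} are non-zero. By Lem. \ref{Iinf}, the quantity of the proposition is therefore $|\mathcal B|^2/\prod_pI_p$, up to an element of $E(i)^\times$ and a constant in $K(i)^\times$. It is equivariant by Lem. \ref{Ip}.
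\end{proof}

\subsection{The stable case}
Put $x=Q_1/P$. We have
$$
\frac{\pi^4Q_1L^\Sigma(\frac12,\Pi\times\sigma_\Lambda)}{L^\Sigma(1,\Pi,\Ad)}
=x\cdot\frac{\pi^{-2}L^\Sigma(\frac12,\Pi\times\sigma_\Lambda)}{PQ_2}\cdot\frac{P^2Q_2}{\pi^{-6}L^\Sigma(1,\Pi,\Ad)}.
$$
Apply Prop. \ref{adjoint}, \ref{central} and \ref{bessel}. For every prime $q$, we obtain a field $K$ in which $q$ splits such that $\gamma x(\Pi)=x({}^\gamma\Pi)$ for all $\gamma\in\cG_K$. In particular $x(\Pi)$ is algebraic. The same holds for each conjugate of $\Pi$.

Let $L$ be a finite Galois extension of $\Q$ containing $i$, $E$ and all the components of $x$. Let $\gamma\in\cG$. By Chebotarev's theorem, $\gamma$ agrees on $L$ with some $\gamma'\in\Aut(\C)$ which induces on $\overline\Q$ a Frobenius element at a prime $q$. Choose $K$ for this $q$. Then $\gamma'\in\cG_K$, so
$$\gamma x(\Pi)=\gamma'x(\Pi)=x({}^{\gamma'}\Pi)=x({}^\gamma\Pi).$$
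Thus $x\in E(i)^\times$, and Prop. \ref{PQ} is proved.

\section{Proof of the main results}\label{proofs}

\begin{proof}[Proof of Thm. \ref{main}]
Let $L^*$ be the value of $L(s,\Pi\times\sigma)$ at $n$ in case (i), and its residue in case (ii). It lies in $(E\otimes\R)^\times$. Let $e_\cD$ be a basis of $\cD(M)$. Any generator $r(\varphi,v,v')$ of $\cK$, resp. $z(v,v')$ of $\cZ$, can be written as $\lambda L^*e_\cD$ with $\lambda\in E\otimes\R$.

Pair with $\xi$. By Prop. \ref{deligne} and Prop. \ref{values},
$$
\lambda L^*\pi^{-4n}Q_1^{-1}\in P^{-1}\pi^{-4n}L^*E(i),
$$
and $\lambda\neq0$ for some data. By Prop. \ref{PQ}, $\lambda$ lies in $E(i)\cap(E\otimes\R)=E$. This proves both formulas. The vanishing of $\cZ$ in case (i) is part of Prop. \ref{values}.
\end{proof}

The next result justifies the remark which follows Thm. \ref{main}.

\begin{pro}
Let $n=1$. Assume that there is no pole, and that the transfer of $\Pi$ is not $\Sym^3\sigma$. Then $\cK$ is spanned by the $r(\varphi,v,v')$ with $\int\varphi=0$. These come from $H^5_{\mathcal M}(X,\cV(3))$.
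\end{pro}

\begin{proof}
Suppose first that some unramified Euler factor $L_q(s)$ of $L(s,\Pi\times\sigma)$ is regular at $s=0$. Take data at $q$ with $\varphi_q(0)=0$ and $Z_q=1$, as in Lem. \ref{local}. The local functional equation \cite{So} gives
$$Z_q(1,W_q,W_q',\widehat\varphi_q)=\pm L_q(1)/L_q(0)\neq0,$$
and $\int\widehat\varphi_q=0$. By linearity there are rational data with $\int\varphi=0$ and $Z_\Sigma(1)\neq0$. Their class is non-zero by Prop. \ref{values}, so it spans $\cK$.

Otherwise, at every unramified prime, the two Satake parameters of $\sigma$ are among the four of $\Pi$. The parameters then satisfy
$$\textstyle\bigwedge^2\Pi_q\oplus\Ad\sigma_q=1\oplus(\Pi_q\otimes\sigma_q).$$
Tensoring with $\Ad\sigma_q$ gives an identity of partial $L$-functions:
\begin{multline*}
L(s,\textstyle\bigwedge^2\Pi\times\Ad\sigma)\,L(s,\Ad\sigma\times\Ad\sigma)\\=L(s,\Ad\sigma)\,L(s,\Pi\times\sigma)\,L(s,\Pi\times\Sym^3\sigma).
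\end{multline*}
All the lifts here are isobaric sums of unitary cuspidal representations (\cite{Kim}, \cite{KS}). At $s=1$ the left hand side has a pole, of order at least two if $\sigma$ is dihedral. The first two factors on the right are regular there. Now $\Sym^3\sigma$ is cuspidal if $\sigma$ is not dihedral, and it has two distinct constituents otherwise. In both cases the order of the pole forces the transfer of $\Pi$ to be $\Sym^3\sigma$, which is excluded.
\end{proof}

\begin{proof}[Proof of Cor. \ref{period}]
By Prop. \ref{deligne}, $\cD(M^0)=\pi^{2n}Q_1\cD(M)$. By \eqref{shimura}, the factor is $L(n,\sigma_1\times\sigma)$ up to $E(i)^\times$. Both are real, so they agree up to $E^\times$. Comparing \eqref{lemma} with Thm. \ref{main} (ii) gives the value of $p(\Pi\times\sigma)$.

By \eqref{shimura}, and its first formula applied to $\sigma_1$, we have $L(1,\sigma_1\times\sigma)\sim L(1,\Ad\sigma_1)$. The form $\eta(3z)^8$ has weight $4$, level $9$ and trivial character, and it has complex multiplication by $\Q(\sqrt{-3})$. So $L(1,\Ad\sigma_1)$ is the product of $L(1,\chi_{\Q(\sqrt{-3})})$ and of the value at $4$ of the $L$-function of a Hecke character of type $(6,0)$. By Damerell's theorem, the latter lies in $\varpi^6\pi^{-2}\overline\Q$, where $\varpi=\Gamma(1/3)^3/\pi$. Hence
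$$L(1,\sigma_1\times\sigma)\in\Gamma(1/3)^{18}\pi^{-7}\,\overline\Q^\times.$$
This number is transcendental, because $\pi$ and $\Gamma(1/3)$ are algebraically independent \cite{Chu}.
\end{proof}

\end{document}
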